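\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\on}{\operatorname}
\newcommand{\id}{\on{id}}
\newcommand{\gr}{\on{gr}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fx}{\mathfrak x}
\newcommand{\fy}{\mathfrak y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
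\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\act}{\triangleright}

\begin{document}

\title{Quantization of dynamical $r$-matrices without a polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nondegenerate Lie bialgebra with a splitting $\g=\fl\oplus\fu$ carries a Poisson-Lie (PL) dynamical $r$-matrix, which Enriquez, Etingof and Marshall quantized in the presence of a polarization. We quantize it in general. We also quantize all Poisson homogeneous structures with stabilizer $\fl$, for every Lie bialgebra with a splitting. We show by an example that not every PL dynamical $r$-matrix has a quantization. On the other hand, every usual (modified) dynamical $r$-matrix, over any base, has a twist quantization. This was conjectured by Enriquez and Etingof.
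\end{abstract}

\maketitle

\section*{Introduction}

Enriquez, Etingof and Marshall \cite{EEM} attach a Poisson-Lie (PL) dynamical $r$-matrix $\sigma_\fl^\g$ to each nondegenerate Lie bialgebra with a splitting $\g=\fl\oplus\fu$. They quantize it by inverting a Shapovalov pairing, which requires a polarization $\fu=\fu_+\oplus\fu_-$. We remove this assumption. We also answer the wider question of whether every dynamical $r$-matrix can be quantized: the answer is negative for PL dynamical $r$-matrices and positive for the usual ones.

In Section \ref{s1}, we fix the definitions and exhibit a PL dynamical $r$-matrix, on a Lie bialgebra $\g$ of dimension five, which has no quantization for any choice of $U_\hbar(\g)$ and of the associator (Theorem \ref{thm:counter}). So some hypothesis is needed.

In Section \ref{s2}, we construct dynamical twists when the base $\h$ is a retract of the ambient Lie bialgebra and the $r$-matrix projects to zero in $\wedge^2\h$. We use the link between dynamical $r$-matrices and Lagrangian subalgebras \cite{Lu,KS}, the base algebras of \cite{DM}, and the observation of Li-Bland and \v Severa \cite{LS,Se} that an action with coisotropic stabilizers gives a commutative algebra in the Drinfeld category. The formula for the twist has the shape of a vertex-IRF transformation (compare \cite{EN}).

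In Section \ref{s3}, we reduce to this situation by replacing $\g^*$ with the free product $\h^**\g^*$. This gives the quantization of $\sigma_\fl^\g$ for every nondegenerate splitting (Corollary \ref{cor:sigma}). More generally, we quantize any PL dynamical $r$-matrix with $Z=0$ which takes values in $\wedge^2\fu$, or whose base has zero cobracket, or whose base is reductive in a suitable sense (Theorem \ref{thm:main}). Apart from \cite{EEM}, the closest result is the quantization of the Balog-Feh\'er-Palla $r$-matrices in \cite{EEM2}.

In Section \ref{s4}, we deduce that for any Lie bialgebra with a splitting, all formal Poisson homogeneous spaces with stabilizer $\fl$ are quantizable (Theorem \ref{thm:homog}). For a Levi subalgebra of a simple Lie algebra, generic structures are treated in \cite{DGS,EEM}, and families including the degenerate ones in \cite{Ho}. Other known cases are the split spaces of \cite{EK2} and the case of a zero cobracket \cite{Do}.

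Section \ref{s5} is independent of Sections \ref{s2}--\ref{s4}. There we prove that every modified dynamical $r$-matrix $\h^*\to\wedge^2\g$ has a twist quantization (Theorem \ref{thm:linear}), as conjectured in \cite{EE1} (see also \cite{Ca}, Conjecture 0.1). Earlier results cover formal $r$-matrices with $\h=\g$ \cite{EE1}, polarized and symplectic $r$-matrices \cite{Xu,EE2,AC}, and formal $r$-matrices with $Z=0$ when $\h$ has an invariant complement, or is abelian with a complementary subalgebra \cite{Ca}. Quantizations up to a deformation of $\g$ were obtained for $\h=0$ in \cite{EH} and for certain abelian bases in \cite{Ha}. The equivariant formality of \cite{ENST} is related to the case $Z=0$. Our proof starts from Safronov's description of dynamical $r$-matrices as $1$-shifted Poisson morphisms \cite{Sa} and uses Tamarkin's theorem \cite{Ta,Hi}.

We do not treat the case where $Z$ and the cobracket of $\g$ are both nonzero. In Section \ref{s5}, the associator is produced by the construction and is not prescribed in advance.

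\section{Poisson-Lie dynamical $r$-matrices: definitions and a counterexample}\label{s1}

This section contains the definitions, which are those of \cite{EEM}, a reformulation as a Maurer-Cartan equation, and the counterexample. We work over $\CC$ and write $x\wedge y=x\otimes y-y\otimes x$.

\subsection{The classical equation}

Let $\h\subset\g$ be finite dimensional Lie bialgebras, $q:\g^*\to\h^*$ the restriction map, and $(h_i),(\xi^i)$ dual bases of $\h,\h^*$. The double $\fd(\h)=\h\oplus\h^*$ acts by dressing on
$$\cA=\CC[[H^*]]\simeq\Hom_\h(U(\fd(\h)),\CC).$$
It therefore acts on $\cB=\cA[1/P]$, where $P\in\cA$ is a fixed nonzero element (possibly $1$). Since $\h$ is Lagrangian,
\begin{equation}\label{coiso}
\sum_i (h_if)(\xi^ig)+(\xi^if)(h_ig)=0\qquad(f,g\in\cB).
\end{equation}

We view $\rho\in\wedge^2\g\otimes\cB$ as a map $\wedge^2\g^*\to\cB$. For $v,w,z\in\g^*$, set
\begin{equation}\label{E}
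E_\rho(v,w,z)=\sum_{\rm cyclic}\Big(\rho([v,w],z)+\rho(v,z')\rho(w,z'')-q(z)\rho(v,w)\Big),
\end{equation}
where $z'\otimes z''$ is the cobracket of $z$. This is the tensor $\on{Alt}(\delta\otimes\id)(\rho)+\on{CYB}(\rho)+\on{Alt}({\rm d}^L\rho)$ of \cite{EEM}. If $w_\rho:=w-\rho(w,-)\in\fd(\g)\otimes\cB$, then
\begin{equation}\label{E2}
E_\rho(v,w,z)=\langle[v_\rho,w_\rho],z_\rho\rangle-\sum_{\rm cyclic}q(z)\rho(v,w).
\end{equation}
Let $Z\in(\wedge^3\g)^\g$ be $\delta$-closed. We call $\rho$ a \emph{PL dynamical $r$-matrix for $(H^*,\g,Z)$} if it is $\h$-equivariant and $E_\rho=Z$.

\subsection{The Maurer-Cartan form}\label{s:MC}

Let $B=\wedge\h^*\otimes\cB$ be the Chevalley-Eilenberg complex of $\h$. It is a differential graded (dg) Gerstenhaber algebra, whose bracket comes from the bracket of $\h^*$ and from its action on $\cB$. (It is the Poisson complex of polyvector fields on $H^*$.) The algebra $\wedge\g$, with the Schouten bracket and the differential $\delta$, is also a dg Gerstenhaber algebra, hence so is $B\otimes\wedge\g$.

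Put $\xi=\sum\xi^i\otimes h_i$ and $\Theta=\xi+\rho$. We fix the signs of the brackets, of $\delta$, and of the identification of $\wedge\g$ with antisymmetric tensors, in such a way that
\begin{equation}\label{MC}
(d+\delta)\Theta+\tfrac12[\Theta,\Theta]=\eta_\rho+E_\rho,\qquad
\eta_\rho:=\sum_i\xi^i\otimes(h_i\cdot\rho).
\end{equation}
Here $h_i$ acts on both factors of $\wedge^2\g\otimes\cB$, so $\eta_\rho=0$ means that $\rho$ is equivariant.

\subsection{Quantizations}

Let $U_\hbar(\h)\subset U_\hbar(\g)$ be a quantization of $\h\subset\g$. Let $\cA_\hbar\subset U_\hbar(\h)$ be the quantized formal series Hopf (QFSH) subalgebra, which deforms $\cA$. There is a unique deformation $\cB_\hbar$ of $\cB$ containing $\cA_\hbar$, and the coproduct extends uniquely to an algebra map $\cB_\hbar\to U_\hbar(\h)\wh\otimes\cB_\hbar$ (\cite{EEM}, Proposition 3.9).

Let $\Phi\in U_\hbar(\g)^{\wh\otimes3}$ be an invariant solution of the pentagon equation quantizing $Z$. A \emph{quantization of $\rho$} is an element $\Psi\in U_\hbar(\g)^{\wh\otimes2}\wh\otimes\cB_\hbar$ such that
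\begin{gather}
\Psi^{2,3,4}\Psi^{1,23,4}\Phi^{1,2,3}=\Psi^{1,2,34}\Psi^{12,3,4},\label{Q1}\\
[\Psi,\Delta^{(3)}(y)]=0\quad(y\in\cA_\hbar),\label{Q2}\\
\Psi=1+O(\hbar),\qquad\Psi-\Psi^{2,1,3}=\hbar\rho+O(\hbar^2).\label{Q3}
\end{gather}
The elements $(y-\eps(y))/\hbar$ generate $U_\hbar(\h)$ topologically, so (\ref{Q2}) is invariance under $U_\hbar(\h)$.

\subsection{An $r$-matrix with no quantization}

Let $\g$ have basis $e_{-1},e_0,e_1,e_2,e_3$, with
$$[e_0,e_k]=ke_k,\qquad[e_2,e_{-1}]=e_1,\qquad\delta(e_3)=e_2\wedge e_1.$$
The remaining brackets and cobrackets of basis vectors are zero. The tensor $e_2\wedge e_1$ has weight $3$ and is killed by the $e_k$ with $k\neq0$, so $\g$ is a Lie bialgebra.

\begin{theorem}\label{thm:counter}
Take $\h=\g$ and $\cB=\CC[[G^*]]$. The constant $\rho=e_1\wedge e_{-1}$ is a PL dynamical $r$-matrix for $(G^*,\g,0)$. There is no quantization $U_\hbar(\g)$ for which some $\Psi$ satisfies (\ref{Q2}) and (\ref{Q3}).
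\end{theorem}

\begin{proof}
The tensor $\rho$ is $\g$-invariant, and $e_1,e_{-1}$ commute and are killed by $\delta$. This gives the first claim.

Let $f\in S(\g)^\g$. Applying $e_1,e_2,e_{-1}$ in turn shows that $f$ does not involve $e_0,e_{-1},e_2$. Applying $e_0$ then shows that $f$ is constant. So the center of $U(\g)$ is $\CC$.

Suppose that $\Psi$ exists, and put $K=\hbar^{-1}(\id\otimes\id\otimes\eps)(\Psi-1)$. Then $K$ commutes with the image of $\Delta$, and $K-K^{2,1}\equiv\rho$ modulo $\hbar$. Symmetric co-Hochschild $2$-cocycles of $U(\g)$ are coboundaries, so $e_3$ has a lift $y$ with
$$\Delta(y)\equiv y\otimes1+1\otimes y+\tfrac\hbar2\delta(e_3)\pmod{\hbar^2}.$$
Adding the relation $[\Delta(y),K]=0$ to its flip, we find, modulo $\hbar^2$,
$$[y\otimes1+1\otimes y,K+K^{2,1}]\equiv-\tfrac\hbar2[\delta(e_3),\rho]=\tfrac\hbar2(e_1\otimes e_1^2+e_1^2\otimes e_1).$$
Let $k$ be the image of $K+K^{2,1}$ under the product map. Then $[y,k]\equiv\hbar e_1^3$. The reduction of $k$ modulo $\hbar$ is central, hence scalar. So $e_1^3=[e_3,v]$ for some $v\in U(\g)$. This is impossible, as one sees by passing to $U(\g/\CC e_3)$.
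\end{proof}

\section{Quantization when the base is a retract}\label{s2}

Here we quantize $r$-matrices for a Lie bialgebra $\wt\g$ which retracts onto $\h$. In the application $\wt\g$ is infinite dimensional, so we take its predual $\fb$ as the primary object.

\subsection{The Etingof-Kazhdan functor}\label{s:EK}

Let $\fb$ be a Lie bialgebra of any dimension. Put $\wt\g=\fb^*$ and $\fd=\wt\g\oplus\fb$. Let $(e^\alpha)$ be a basis of $\fb$, with dual functionals $e_\alpha$. By a $\fd$-module we mean a Drinfeld-Yetter module over $\fb$: the action of $\wt\g$ comes from a coaction of $\fb$. Then $t=\sum e_\alpha\otimes e^\alpha+e^\alpha\otimes e_\alpha$ acts on tensor products.

Fix an even group-like associator $\varphi$ \cite{Dr1}. Let $\cD(\fb)$ be the Drinfeld category of $\fd$-modules, with associativity constraint $\varphi(\hbar t^{1,2},\hbar t^{2,3})$ and braiding ${\rm flip}\circ e^{-\hbar t/2}$. We use the following result, in which we have changed the sign of $\hbar$.

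\begin{theorem}[\cite{EK1}; \cite{ATL}, Sections 2 and 6]\label{thm:EK}
There is a quantized enveloping algebra $U_\hbar(\fb)$ and a braided tensor functor $Q$ from $\cD(\fb)$ to Drinfeld-Yetter modules over $U_\hbar(\fb)$ with the following properties. One has $Q(M)=M[[\hbar]]$, the action and coaction on $Q(M)$ quantize those on $M$, and the tensor structure is the identity modulo $\hbar$. The coaction takes values in the QFSH subalgebra $\cH\simeq\wh S(\fb)[[\hbar]]$ of $U_\hbar(\fb)$. All the structure maps are given by universal (propic) formulas.
\end{theorem}

Universality has two consequences. First, the theorem applies to modules which are complete for a linear topology, and to direct sums of these. Second, $Q$ is \emph{natural}: given a morphism of Lie bialgebras, maps of modules which intertwine the actions and coactions also intertwine the quantized actions, coactions and tensor structures.

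We transpose this statement. Let $U=U_\hbar(\wt\g)$ be the continuous dual of $\cH$, with the opposite coproduct. We write $U^{\otimes n}\otimes Q(M)$ for the space of continuous maps $\cH^{\wh\otimes n}\to Q(M)$; formulas in Sweedler notation for $U$ abbreviate their transposes. If $\fb$ is finite dimensional and $M$ is discrete, this space is the $\hbar$-adic tensor product. For finite dimensional $\fb$, the QFSH subalgebra of $U$ is $U_\hbar(\fb)^*$ \cite{Ga}. From now until the end of Section \ref{s4}, $U_\hbar(\h)\subset U_\hbar(\g)$ is the quantization obtained in this way from $q:\g^*\to\h^*$.

The space $Q(M)$ has a left action $\act$ and a left coaction $\Delta_M(m)=m_{(-1)}\otimes m_{(0)}$ of $U$. They satisfy
\begin{gather}
\Delta_M(m)=1\otimes m-\hbar\sum e_\alpha\otimes e^\alpha m+O(\hbar^2),\label{coact}\\
m_{(-1)}\otimes u\act m_{(0)}=(S(u_{(1)})\otimes1)\,\Delta_M(u_{(2)}\act m)\,(u_{(3)}\otimes1).\label{YD}
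\end{gather}

Let $M$ be a commutative algebra on which $\fd$ acts by derivations. We call it \emph{coisotropic} if its product vanishes on the image of $t$. The triple product then vanishes on the image of each $t^{i,j}$, so $M$ is a commutative associative algebra in $\cD(\fb)$ (see \cite{LS,Se}). Hence $Q(M)$ is a module algebra and a comodule algebra over $U$, and
\begin{equation}\label{comm}
mn=(m_{(-1)}\act n)\,m_{(0)},\qquad[m,n]=\hbar\sum(e_\alpha m)(e^\alpha n)+O(\hbar^2).
\end{equation}

\subsection{The base algebra}

For $\fb=\h^*$, the algebras $\cA$ and $\cB$ are coisotropic by (\ref{coiso}). We give them the discrete topology.

\begin{lemma}\label{lem:base}
$Q(\cB)$ is isomorphic to $\cB_\hbar$ as a $U_\hbar(\h)$-comodule algebra, by a map which is the identity modulo $\hbar$.
\end{lemma}

\begin{proof}
We first correct the duality of $\cD(\h^*)$, as is done for the Kontsevich integral in \cite{LM}. Two invariant pairings $p_i:V_i'\otimes V_i\to\CC$ define a pairing on $(V_2'\otimes V_1')\otimes(V_1\otimes V_2)$. Denote it by $p_1\diamond p_2$ when it is formed in $\cD(\h^*)$, and by $p_1\cdot p_2$ when it is formed in vector spaces. Moving all operators to $V_1\otimes V_2$ gives
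$$p_1\diamond p_2=(p_1\cdot p_2)\circ(\id\otimes f),$$
where $f\in1+\hbar(U(\fd)^{\otimes2})^\fd[[\hbar]]$ does not depend on the $p_i$.

The transpose of the braiding is the braiding, and $f$ commutes with $t$, so $f=f^{2,1}$. As $\varphi$ is even and group-like, reversing its words gives $\varphi^{-1}$. Comparing the two ways of combining three pairings then yields $\varphi f^{1,2}f^{12,3}=f^{2,3}f^{1,23}\varphi$. The leading term of $f-1$ is therefore a symmetric invariant co-Hochschild cocycle, hence the coboundary of a central element. By induction, $f=\Delta(z)(z\otimes z)^{-1}$ for a central $z=1+O(\hbar)$. Setting $\wt p=p\circ(\id\otimes z)$, we obtain $\wt p_1\diamond\wt p_2=\wt{p_1\cdot p_2}$.

Let $M=U(\fd)/U(\fd)\h$ and let $p:M\otimes\cA\to\CC$ be the canonical pairing. By the above, the coproduct of $M$ and the product of $\cA$ are adjoint for $\wt p$ in $\cD(\h^*)$. Their images under $Q$ are thus adjoint. Naturality, applied to $0\to\h^*$ and $\CC\cdot1\subset M$, shows that $1\in Q(M)$ is group-like. Pairing with it is a character $\chi$ of $Q(\cA)$, which deforms the counit.

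Now $(\id\otimes\chi)\circ\Delta_\cA$ is a morphism of comodule algebras $Q(\cA)\to U_\hbar(\h^*)^*=\cA_\hbar$. It is the identity modulo $\hbar$, hence bijective. The statement for $\cB$ follows from the uniqueness of the localization.
\end{proof}

\subsection{The algebra attached to an $r$-matrix}\label{s:N}

Assume that $\fb$ contains $\h^*$ as a Lie subbialgebra, and that $q:\fb\to\h^*$ is a Lie bialgebra retraction. Dually, we have $\h\subset\wt\g$ and a projection $\theta:\wt\g\to\h$. We also write $\theta$ for the induced Hopf algebra projection $U\to U_\hbar(\h)\subset U$. Formulas (\ref{E})--(\ref{MC}) make sense for maps $\rho:\wedge^2\fb\to\cB$. We assume that
\begin{equation}\label{hyp}
\eta_\rho=0,\qquad E_\rho=0,\qquad\rho|_{\wedge^2\h^*}=0.
\end{equation}

Let $H\subset\wt G$ be the formal groups of $\h\subset\wt\g$. Let $\cN\subset\prod_kS^k(\fb)\otimes\cB$ be the algebra of formal functions $n:\wt G\to\cB$ such that $n(hg)=h\cdot n(g)$ for $h\in H$. The group $\wt G$ acts on $\cN$ by right translations. Evaluation at the unit $e$ identifies the $\ker\theta$-invariants of $\cN$ with $\cB$.

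Define $\nabla_a:\cN\to\cB$, depending $\cB$-linearly on $a\in\fd\wh\otimes\cB$, by
$$\nabla_xn=(xn)(e)\quad(x\in\wt\g),\qquad\nabla_{w_\rho}n=q(w)\cdot n(e)\quad(w\in\fb).$$

\begin{proposition}\label{prop:N}
The formula $(an)(g)=\nabla_{\on{Ad}(g)a}(gn)$ extends the action of $\wt\g$ to an action of $\fd$, for which $\cN$ is a coisotropic algebra. The inclusion $\cB\subset\cN$ is $\h^*$-linear.
\end{proposition}

\begin{proof}
For $h\in\h$ we have $h\cdot\nabla_an=\nabla_{[h,a]}n+\nabla_a(hn)$. For $a\in\wt\g$ this is the equivariance of $n$. For $a=w\in\fb$, the two sides differ by $\nabla_{(h\cdot\rho)(w,-)}n=0$. So $an\in\cN$.

The operators $a$ are continuous derivations and $g(an)=(\on{Ad}(g)a)(gn)$. Hence the commutation relations involving $\wt\g$ hold, and the others need only be checked at $e$. Let $v,w\in\fb$, and put
$$s=[v_\rho,w_\rho]+q(v)w_\rho-q(w)v_\rho,$$
where $q(v),q(w)$ act on the coefficients in $\cB$. Expanding the definitions gives
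$$\nabla_v(wn)-\nabla_w(vn)-\nabla_{[v,w]}n=q([v,w])\,n(e)-\nabla_sn.$$
By (\ref{E2}), $\langle s,z_\rho\rangle=q(z)\rho(v,w)$ for all $z\in\fb$. So $s=(s_\fb)_\rho+\sum(\xi^i\rho(v,w))\,h_i$, where $s_\fb$ is the $\fb$-component of $s$. The equivariance of $\rho$ gives $\langle h_i,s\rangle=\langle h_i,[v,w]\rangle+h_i\rho(v,w)$. Therefore
$$\nabla_sn=q([v,w])\,n(e)+\sum_i(h_i\rho(v,w))(\xi^in(e))+(\xi^i\rho(v,w))(h_in(e)).$$
The sum vanishes by (\ref{coiso}), so we have an action.

Coisotropy is also checked at $e$, where it follows from (\ref{coiso}) and the antisymmetry of $\rho$. Finally, $\h^*$ normalizes $\ker\theta$ in $\fd$, so it preserves $\cB$. It acts there in the original way because $\rho|_{\wedge^2\h^*}=0$.
\end{proof}

By naturality, $Q(\cB)$ is a subalgebra of $Q(\cN)$ on which $U$ acts through $\theta$. By induction on the order in $\hbar$,
\begin{equation}\label{inv}
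Q(\cB)=\{n\in Q(\cN)\mid u\act n=\theta(u)\act n\text{ for all }u\in U\}.
\end{equation}
The map $(\theta\otimes\id)\circ\Delta_\cN$ makes $Q(\cN)$ a $U_\hbar(\h)$-comodule algebra, and extends the coaction on $Q(\cB)$. Superscripts such as $X^{1,23}$ will refer to this coaction.

\subsection{Construction of the twist}

\begin{lemma}\label{lem:X}
There is an invertible $X\in U\otimes Q(\cN)$ which reduces modulo $\hbar$ to the function $g\mapsto\theta(g)^{-1}g$ and satisfies
$$u\act X=\theta S(u_{(1)})\,X\,u_{(2)}\qquad(u\in U).$$
Here $\act$ is applied to the second factor, and the products are taken in the first.
\end{lemma}

\begin{proof}
Let $\cR$ be the algebra of formal functions on $H\backslash\wt G$. It is a $\fd$-module, by the case $\cB=\CC$, $\rho=0$ of the above construction. Naturality for $q$ shows that evaluation at $e$ is a $U_\hbar(\h)$-invariant functional on $Q(\cR)$. So $r\mapsto\big(u\mapsto(u\act r)(e)\big)$ is a $U$-linear map from $Q(\cR)$ to the space of left $U_\hbar(\h)$-invariant elements of $\cH$. Modulo $\hbar$ it is an isomorphism onto the classical invariants, hence it is an isomorphism. The $U$-valued function $u\mapsto\theta S(u_{(1)})u_{(2)}$ is left $U_\hbar(\h)$-invariant. It thus defines an element of $U\otimes Q(\cR)$, which obeys the required rule.

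It remains to deform the inclusion $\cR\subset\cN$, which is only $\wt\g$-linear, to a $U$-linear map. Let $M=\on{Ind}_{\wt\g}^\fd\CC=\bigoplus_kS^k(\fb)$. By Frobenius reciprocity, the inclusion extends to a $\fd$-linear map $M\otimes\cR\to\cN$. This map is continuous on each summand $S^k(\fb)\wh\otimes\cR$. Applying $Q$ gives a $U$-linear map $Q(M)\otimes Q(\cR)\to Q(\cN)$. By naturality $1\in Q(M)$ is $U$-invariant, and we restrict to $1\otimes Q(\cR)$.
\end{proof}

\begin{theorem}\label{thm:retract}
Under the assumptions (\ref{hyp}), the element
$$\Psi=X^{1,23}X^{2,3}(X^{12,3})^{-1}$$
belongs to $U^{\otimes2}\otimes\cB_\hbar$ and satisfies (\ref{Q1})--(\ref{Q3}) with $\Phi=1$.
\end{theorem}

\begin{proof}
By (\ref{YD}) and Lemma \ref{lem:X},
$$u\act X^{1,23}=\big(\theta S(u_{(2)})\otimes\theta S(u_{(1)})\big)X^{1,23}\big(u_{(3)}\otimes\theta(u_{(4)})\big).$$
So both $Y=X^{1,23}X^{2,3}$ and $Y=X^{12,3}$ satisfy $u\act Y=\Delta\theta S(u_{(1)})\,Y\,\Delta(u_{(2)})$. It follows that
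\begin{equation}\label{actPsi}
u\act\Psi=\Delta\theta S(u_{(1)})\,\Psi\,\Delta\theta(u_{(2)}).
\end{equation}
The right side depends only on $\theta(u)$. By (\ref{inv}) and Lemma \ref{lem:base}, $\Psi\in U^{\otimes2}\otimes\cB_\hbar$.

For $n\in Q(\cN)$, (\ref{comm}) and (\ref{actPsi}) give
$$n^{123}\Psi=\Delta\theta(n_{(-2)})\,(n_{(-1)}\act\Psi)\,n_{(0)}=\Psi\,n^{123}.$$
This contains (\ref{Q2}). It also shows that $\Psi^{2,3,4}$ commutes with $X^{1,234}$. Both sides of (\ref{Q1}) are then equal to $X^{1,234}X^{2,34}X^{3,4}(X^{123,4})^{-1}$.

Since $X$ is group-like modulo $\hbar$, we have $\Psi=1+O(\hbar)$. Antisymmetrize the identity $\Psi X^{12,3}=X^{1,23}X^{2,3}$ in the first two factors, divide by $\hbar$, set $\hbar=0$ and evaluate at $e$. As $X(e)=1$, the left side gives the classical limit of $\Psi$. Put $\bar\theta=\id-\theta$. Modulo $\hbar$ we have $\nabla_xX=\bar\theta(x)$ and $\nabla_wX=\bar\theta(\rho(w,-))$. On the right side, the commutator in (\ref{comm}) thus contributes $(\bar\theta\otimes\bar\theta)\rho$, and the coaction (\ref{coact}) contributes $(\bar\theta\otimes\theta+\theta\otimes\bar\theta)\rho$. Since $(\theta\otimes\theta)\rho=0$, the total is $\rho$.
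\end{proof}

\section{Free products and the quantization of $\sigma_\fl^\g$}\label{s3}

We now lift $r$-matrices to the setting of Section \ref{s2}. The equation $E_\rho=0$ is solved by induction on the length of words in a free product. The difficulty is to keep the solution equivariant.

\subsection{Statement}

A \emph{splitting} of a Lie bialgebra $\g$ is a decomposition $\g=\fl\oplus\fu$ in which $\fl$ is a Lie subbialgebra, $[\fl,\fu]\subset\fu$ and $\delta(\fu)\subset\g\wedge\fu$.

\begin{theorem}\label{thm:main}
Let $\rho\in\wedge^2\g\otimes\cB$ be a PL dynamical $r$-matrix for $(H^*,\g,0)$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\g=\h\oplus\fu$ is a splitting and $\rho\in\wedge^2\fu\otimes\cB$;
\item[(b)] $\delta|_\h=0$;
\item[(c)] $\h$ is reductive, and its center is killed by $\delta$ and acts semisimply on $\g$.
\end{enumerate}
Then $\rho$ has a quantization $\Psi\in U_\hbar(\g)^{\wh\otimes2}\wh\otimes\cB_\hbar$, with $\Phi=1$.
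\end{theorem}

Case (c) includes the Levi subalgebras of a semisimple Lie algebra with its standard cobracket. For a nondegenerate splitting, $\sigma_\fl^\g$ belongs to $\wedge^2\fu\otimes\CC[[L^*]][1/P_\fl^\g]$ and is a PL dynamical $r$-matrix for $(L^*,\g,0)$ (\cite{EEM}, Section 2.3). So case (a) gives:

\begin{corollary}\label{cor:sigma}
For every nondegenerate Lie bialgebra with a splitting, $\sigma_\fl^\g$ has a quantization. Only $P_\fl^\g$ needs to be inverted.
\end{corollary}

\subsection{A lifting criterion}

Put $\fa=\h^*$ and $\fc=\g^*$, and let $\fb=\fa*\fc$ be their free product as Lie algebras. The two cobrackets extend uniquely to a cocycle on $\fb$, which makes $\fb$ a Lie bialgebra. The identity of $\fa$ and $q:\fc\to\fa$ define a retraction $q:\fb\to\fa$.

A \emph{lift} of $\rho$ is a map $r:\wedge^2\fb\to\cB$ which satisfies (\ref{hyp}) and restricts to $\rho$ on $\wedge^2\fc$. The inclusion $\fc\subset\fb$ induces a Hopf algebra map $U\to U_\hbar(\g)$, which is the identity on $U_\hbar(\h)$. This map sends the twist that Theorem \ref{thm:retract} attaches to a lift to a quantization of $\rho$. It is therefore enough to construct a lift.

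Filter $\fb$ by the length of words, and $\wedge\fb$ by total length. The terms $F_n$ are finite dimensional and stable under the coadjoint action of $\h$. The cobracket raises length by at most $1$. Since $U(\fb)=U(\fa)*U(\fc)$, the PBW theorem gives $\gr\fb=\fa^\circ*\fc^\circ$, where $^\circ$ means that the bracket is replaced by zero. Let $\partial$ be the Chevalley-Eilenberg boundary. Homology in positive degrees is additive for free products, so
\begin{equation}\label{hom}
H_p(\gr\fb)=\wedge^p\fa\oplus\wedge^p\fc\qquad(p\geq1).
\end{equation}

\begin{lemma}\label{lem:crit}
Let $D\subset\wedge^2\fb$ be an $\h$-submodule containing $\wedge^2\fa\oplus\wedge^2\fc$. Let $\tau:D\to\cB$ be an equivariant map extending $0\oplus\rho$, and let $Y\subset\wedge^3\fb$ be a subspace. Assume that
\begin{enumerate}
\item[(i)] $E_r|_Y=0$ for every linear extension $r$ of $\tau$ to $\wedge^2\fb$;
\item[(ii)] $\gr D+\partial(\wedge^3\gr\fb)=\wedge^2\gr\fb$;
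\item[(iii)] $\gr D\cap\partial(\wedge^3\gr\fb)\subset\partial(\gr Y)$.
\end{enumerate}
Then $\tau$ extends to a lift of $\rho$.
\end{lemma}

\begin{proof}
Say that a cochain on $\fb$ has order $\geq n$ if it vanishes on $F_{n-1}$. Then $\xi$ has order $\geq1$ and $r$ has order $\geq2$. The bracket in (\ref{MC}) has two parts. The one coming from $B$ adds orders, and the Schouten part adds them and subtracts at most $1$.

Let $r$ be an extension of $\tau$ such that $\eta_r$ and $E_r$ have order $\geq n$; for $n=1$ any extension will do. The Bianchi identity is $(d+\delta+[\xi+r,-])(\eta_r+E_r)=0$. Its components on $\wedge^4\fb$ and $\wedge^3\fb$ show that
\begin{enumerate}
\item[(1)] $E_r\circ\partial$ has order $>n$;
\item[(2)] if $E_r$ has order $>n$, then so does $\eta_r\circ\partial$.
\end{enumerate}
Consider the functional induced by $E_r$ on $\gr_n\wedge^3\fb$. It kills the boundaries by (1). It kills $\wedge^3\fa\oplus\wedge^3\fc$, because $\fa,\fc$ are subbialgebras and $E_\rho=0$. By (\ref{hom}) it kills all cycles, so it has the form $-\phi\circ\partial$. By (i) and (iii), we may take $\phi$ to vanish on $\gr_nD$.

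Extend $\phi$ to a map $\wedge^2\fb\to\cB$ vanishing on $D+F_{n-1}$, and replace $r$ by $r+\phi$. Now $E_r$ has order $>n$, and $\eta_r$ still has order $\geq n$. The functional induced by $\eta_r$ on $\gr_n\wedge^2\fb$ kills $\gr_nD$, because $\tau$ is equivariant. It kills the boundaries by (2). By (ii), $\eta_r$ has order $>n$. The successive corrections have increasing order, so they converge to a lift.
\end{proof}

\subsection{Sections of the bracket}

\begin{lemma}\label{lem:sec}
Let $\fx,\fy$ be Lie algebras, $\ff=\fx*\fy$, and let $\fj\subset\ff$ be the ideal generated by $\fy$. Then $\fj$ is a projective $U(\fx)$-module. There are subspaces $\Sigma'(\fx,\fy)\subset\wedge^2\ff$ and $\Sigma(\fx,\fy)\subset\wedge^2\fj$ on which $\partial$ is injective, such that
$$\ff=\fx\oplus\fy\oplus\partial\Sigma',\qquad\fj=\fy\oplus[\fx,\fj]\oplus\partial\Sigma.$$
They are stable under derivations of $\fx$ and $\fy$. For filtered $\fx,\fy$, their formation commutes with $\gr$.
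\end{lemma}

\begin{proof}
The kernel of $U(\ff)\to U(\fx)$ is a free $U(\fx)$-bimodule, hence is free for the adjoint action. By the PBW theorem, $\fj$ is a direct summand of it.

Suppose first that $\fx,\fy$ are abelian. Let $\ff_0$ be the free Lie algebra on $\fx\oplus\fy$ and $\fj_0$ the ideal generated by $\fy$. The bracket gives surjections
$$\wedge^2\ff_0\to\ff/(\fx+\fy),\qquad\wedge^2\fj_0\to\fj/(\fy+[\fx,\fj])$$
of polynomial functors of the vector spaces $\fx,\fy$. Such functors form a semisimple category. We fix functorial sections of these two maps.

For arbitrary $\fx,\fy$, let $\Sigma',\Sigma$ be the images in $\wedge^2\ff$ of the same sections. Filter $\ff$ by the number of letters, so that $\gr\ff=\fx^\circ*\fy^\circ$. By the first claim $H_1(\fx^\circ,\gr\fj)=0$, whence $\gr[\fx,\fj]=[\fx^\circ,\gr\fj]$. The decompositions now follow from the abelian case. The last assertions hold because $\Sigma',\Sigma$ are isomorphic images of polynomial functors.
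\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, cases (b) and (c)]
We look for an $\h$-submodule $\Sigma'\subset\wedge^2\fb$ such that $\gr\Sigma'$ is a complement to the cycles. In case (b), $\h$ acts on $\fb$ by derivations, and we take $\Sigma'(\fa,\fc)$. In case (c), the center of $\h$ acts by semisimple derivations, so $\wedge^2\fb$ is a semisimple $\h$-module. As $\h$ always acts on $\gr\fb$ by derivations, $\Sigma'$ exists again.

Put $D=\wedge^2\fa\oplus\wedge^2\fc\oplus\Sigma'$, $\tau|_{\Sigma'}=0$ and $Y=0$. By (\ref{hom}), $\gr D$ is a complement to the boundaries, so Lemma \ref{lem:crit} applies.
\end{proof}

\subsection{The case of a splitting}

Assume (a). Then $\fc=\fa_1\ltimes\fy$, where $\fa_1=\fu^\perp\simeq\fa$ and $\fy=\h^\perp$. Both summands are $\h$-stable. Set
$$\fk=\ker(q:\fb\to\fa),\qquad\fx=\ker(q:\fa*\fa_1\to\fa),\qquad\fj=\ker(\fb\to\fa*\fa_1).$$
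The decompositions $\fb=\fa\oplus\fk$ and $\fk=\fx\oplus\fj$ are compatible with the filtration. The subalgebra $\fd(\h)=\h\oplus\fa$ of $\fd$ normalizes $\fk$, so it acts on $\fk$ by derivations.

For $c\in\fc$, put $\bar c=c-q(c)$. These elements form an $\h$-submodule $W=W_0\oplus\fy$ of $\fk$, where $W_0$ comes from $\fa_1$. For $p\geq1$, let
$$I_p=U(\fa)\cdot\wedge^pW\subset\wedge^p\fk,\qquad I_2'=U(\fa)\cdot\wedge^2\fy\subset\wedge^2\fj.$$
The part of $\fa^\circ*\fc^\circ$ which is linear in $\fc$ is $S(\fa)\otimes\fc$. Hence $U(\fa)\otimes W\to I_1$ is an isomorphism of filtered spaces. Using the coproduct of $U(\fa)$, the same follows for $U(\fa)\otimes\wedge^pW\to I_p$. So $I_p$ and $I_2'$ are the $\fd(\h)$-modules induced from the $\h$-modules $\wedge^pW$ and $\wedge^2\fy$. The identity
\begin{equation}\label{bar}
[\bar c,\bar c']=\overline{[c,c']}-[q(c),\bar c']+[q(c'),\bar c]
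\end{equation}
shows that $I=\bigoplus_pI_p$ is a subcomplex of $\wedge\fk$. The Lie algebra $\fx$ is generated by $U(\fa)\cdot W_0$, so it is $\h$-stable.

\begin{lemma}\label{lem:k}
After passing to $\gr\fb$, the inclusion $I\subset\wedge^{\geq1}\fk$ is a quasi-isomorphism, $H_2(\fk)=\wedge^2\fy$, and $\fk=\fx*\fy$.
\end{lemma}

\begin{proof}
We have $\wedge\fb=\wedge\fa\oplus C_\bullet(\fa,\wedge^{\geq1}\fk)$. By (\ref{hom}), the second summand has homology $\wedge^{\geq1}\fc$. The $I_p$ are free $\fa$-modules, so $C_\bullet(\fa,I)$ is quasi-isomorphic to $I/\fa I=\wedge^{\geq1}W$. Its homology is thus represented by $\wedge^{\geq1}\fc$ as well. So $I\subset\wedge^{\geq1}\fk$ becomes a quasi-isomorphism after applying $C_\bullet(\fa,-)$. Homology of minimal length in its cone would survive this operation, so the cone is acyclic.

By (\ref{bar}), $I=S(\fa)\otimes\wedge^{\geq1}(W_0\oplus\fy)$ carries the Koszul differential of the isomorphism $W_0\simeq\fa$. Hence $H_1(\fk)=S^{>0}(\fa)\oplus\fy$, and $H_p(\fk)=\wedge^p\fy$ for $p\geq2$. Since $\fx$ is the part of $\fk$ of degree $0$ in $\fy$, we get $H_p(\fk)=H_p(\fx)\oplus H_p(\fy)$ for $p\geq1$. So $\fx*\fy\to\fk$ is a homology isomorphism of positively graded Lie algebras, hence an isomorphism.
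\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, case (a)]
Let $\Sigma\subset\wedge^2\fj$ be the image of $\Sigma(\fx,\fy)$. Set
\begin{align*}
D&=\wedge^2\fa\ \oplus\ \fa\wedge I_1\ \oplus\ \fx\wedge\fk\ \oplus\ I_2'\ \oplus\ \Sigma,\\
Y&=\wedge^2\fa\wedge I_1\ +\ \fa\wedge I_2\ +\ \wedge^2\fx\wedge\fk.
\end{align*}
In $\gr\fb$, the map $\partial$ kills $I_2'$ and is injective on $\Sigma$. So the sum defining $D$ is direct and compatible with $\gr$. The space $D$ is $\h$-stable, and contains $I_2$ and $\wedge^2(\fa\oplus\fc)$.

Let $\tau$ be the $\fd(\h)$-linear extension of $\rho|_{\wedge^2\fy}$ on $I_2'$, and zero on the other summands. It is $\h$-equivariant, and it is $\fa$-linear on $I_2$. It extends $0\oplus\rho$ because $\rho\in\wedge^2\fu\otimes\cB$. We check the conditions of Lemma \ref{lem:crit}.

\emph{Condition} (i). Let $r$ extend $\tau$. The space $\fa\oplus I_1=\fa+U(\fa)\cdot\fc$ is an $\fa$-stable Lie subcoalgebra, and $r(\fa,\fa\oplus I_1)=0$. So every term of (\ref{E}) vanishes on $\wedge^2\fa\wedge I_1$. For $a\in\fa$ and $c\in I_2$ we have $\partial c\in I_1$, and what remains of $E_r(a\wedge c)$ is $\tau(a\cdot c)-a\cdot\tau(c)=0$.

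Now let $v,w\in\fx$ and $z\in\fk$. Since $r(\fx,\fk)=0$ and $q(\fk)=0$, only the quadratic terms of $E_r(v,w,z)$ can be nonzero. The term containing the cobracket of $z$ vanishes because $\fk$ is a coideal. As $\fx$ is $\h$-stable, the cobrackets of $v$ and $w$ lie in $\wedge^2\fk+\fa\wedge\fx$. The other two terms therefore also contain a factor from $r(\fx,\fk)$.

For (ii) and (iii) we work in $\gr\fb$. In length $2$, the space $D$ is everything and there are no boundaries. In length $\geq3$, the $2$-cycles are boundaries by (\ref{hom}).

\emph{Condition} (ii). We must show that $\partial D$ contains all elements of $\fk$ of length $\geq3$. It contains $\fa\cdot I_1+[\fx,\fk]+\partial\Sigma$. We have $\fx\subset I_1+[\fx,\fx]$ and $I_1=W\oplus\fa\cdot I_1$. By Lemmas \ref{lem:sec} and \ref{lem:k}, $\fj=\fy\oplus[\fx,\fj]\oplus\partial\Sigma$. This proves the claim.

\emph{Condition} (iii). Let $c\in D$ be a cycle of length $\geq3$, homogeneous in $\fy$.

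If its degree in $\fy$ is $\geq2$, write $c=c_1+c_2+s$, with $c_1\in\fx\wedge\fj$, $c_2\in I_2'$ and $s\in\Sigma$. Then $\partial s\in[\fx,\fj]$, so $s=0$. Thus $c_1$ is a cycle, and it lies in $\partial(\wedge^2\fx\wedge\fj)$ because $H_1(\fx,\fj)=0$. Finally, $c_2\in\fa\cdot I_2'=\partial(\fa\wedge I_2')$.

In degree $\leq1$ in $\fy$, all of $\wedge^3\fk$ is contained in $Y$. Write $c=c_1+c_2$, with $c_1\in\wedge^2\fk$ and $c_2\in\fa\wedge I_1$. Then $\partial c_2\in I_1\cap[\fk,\fk]$, which equals $\partial I_2$ by Lemma \ref{lem:k}. After moving an element of $I_2$ from $c_1$ to $c_2$, both are cycles. The second homology groups of $\wedge\fk$ and of $C_\bullet(\fa,I)$ lie in length $2$. So $c_1$ and $c_2$ are boundaries in these complexes, and $c\in\partial Y$.
\end{proof}

\section{Quantization of Poisson homogeneous spaces}\label{s4}

Let $\g=\fl\oplus\fu$ be a finite dimensional Lie bialgebra with a splitting, not necessarily nondegenerate, and let $L\subset G$ be the formal groups. We extend each Poisson homogeneous structure to a dynamical $r$-matrix and apply Theorem \ref{thm:main}. We work with $L\backslash G$; the case of $G/L$ follows by inversion.

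\begin{theorem}\label{thm:homog}
Every Poisson homogeneous structure on $L\backslash G$ has a $U_\hbar(\g)$-equivariant quantization.
\end{theorem}

\begin{proof}
By \cite{Dr2}, such a structure is determined by its value $\rho_0\in\wedge^2\fu$ at the origin, and $\fl\oplus\fm$ is a Lagrangian subalgebra of $\fd(\g)$, where $\fm=\{w_{\rho_0}\mid w\in\fu^*\}$.

The subalgebra $\fd(\fl)\subset\fd(\g)$ acts on its orthogonal $\fu\oplus\fu^*$. Let $x$ run over its formal group. The Lagrangian subspace $\on{Ad}(x^{-1})\fm$ depends only on the coset $Lx$ and is transverse to $\fu$. It is therefore equal to $\{w_{\rho(x)}\mid w\in\fu^*\}$ for a unique $\rho\in\wedge^2\fu\otimes\cA$.

The space of sections of this family is stable under the diagonal action of $\fd(\fl)$. Hence
$$\langle[z,v_\rho],w_\rho\rangle=z\cdot\rho(v,w)\qquad(z\in\fd(\fl),\ v,w\in\fu^*).$$
For $z\in\fl$, this says that $\rho$ is equivariant. For $z\in\fl^*$, it says by (\ref{E2}) that $E_\rho(v,w,z)=0$. Also, $E_\rho$ vanishes on $\wedge^3\fu^*$, because $\on{Ad}(x^{-1})(\fl\oplus\fm)$ is a Lagrangian subalgebra. If two arguments lie in $\fl^*$, all terms of (\ref{E2}) vanish. So $\rho$ is a PL dynamical $r$-matrix.

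Let $\Psi$ be the quantization given by Theorem \ref{thm:main}(a), and put $J=(\id\otimes\id\otimes\eps)(\Psi)$. Let $U_\hbar(\fl)_+$ be the augmentation ideal. The right $U_\hbar(\g)$-module $C=U_\hbar(\g)/U_\hbar(\fl)_+U_\hbar(\g)$ is a flat deformation of $U(\g)/\fl U(\g)$. Since $J$ commutes with $\Delta(U_\hbar(\fl))$, the rule $[u]\mapsto[J\Delta(u)]$ defines a module map $C\to C\wh\otimes C$.

Applying $\eps$ to the last factor of (\ref{Q1}) gives $J^{2,3}J^{1,23}=\Psi J^{12,3}$. In $C^{\wh\otimes3}$, the right side has the same class as $J^{1,2}J^{12,3}$. So $C$ is a module coalgebra. Its dual is an equivariant quantization of $L\backslash G$, whose Poisson bivector at the origin is $\rho_0$.
\end{proof}

\section{Quantization of dynamical $r$-matrices with a linear base}\label{s5}

In this section $\delta=0$, the subalgebra $\h\subset\g$ is arbitrary, and so is $Z\in(\wedge^3\g)^\g$. We solve the twist equation up to homotopy in a universal Gerstenhaber algebra, where there are no obstructions, and then specialize.

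\subsection{Statement}

We allow $\cB$ to be $\wh S(\h)[1/P]$, or the algebra of holomorphic or meromorphic functions on an open subset of $\h^*$. An element of $\h^*$ acts by minus the directional derivative. The algebra $\cB_\hbar$ is $\cB[[\hbar]]$ with the PBW star-product. Its coaction is the shift operator which extends $x\mapsto\hbar x\otimes1+1\otimes x$, $x\in\h$.

\begin{theorem}\label{thm:linear}
For each pair $(\g,Z)$ there is a counital associator $\Phi=1+O(\hbar^2)$ in $(U(\g)^{\otimes3})^\g[[\hbar]]$ with the following property. For every $\h\subset\g$ and every equivariant $\rho\in\wedge^2\g\otimes\cB$ with $E_\rho=Z$, there exists
$$\Psi=1+\tfrac\hbar2\rho+O(\hbar^2)\ \in\ (U(\g)^{\otimes2}\otimes\cB)^\h[[\hbar]]$$
satisfying (\ref{Q1}).
\end{theorem}

Antisymmetrizing the coefficient of $\hbar^2$ in (\ref{Q1}) then shows that $\Phi$ quantizes $Z$. In the conventions of \cite{EE1,Ca}, the pair $(\Phi,\Psi^{-1})$ is a twist quantization of the modified dynamical $r$-matrix $-\rho$.

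\subsection{The monoidal category of a Gerstenhaber algebra}

If $A$ is a dg Gerstenhaber algebra, the cofree Lie coalgebra on $A[1]$ is a dg Lie bialgebra. Quantizing it gives the following result.

\begin{theorem}[\cite{Ta}; \cite{Hi}, Sections 6 and 7]\label{thm:Ta}
The tensor coalgebra $T^c(A[1])$ has a dg bialgebra structure with the following properties. The components $m_n$ $(n\geq2)$ of the differential and $m_{p,q}$ of the product $*$ are universal expressions in the product and the bracket of $A$. Moreover $m_1=d$, $m_2$ is the product, and $m_{1,1}$ is a nonzero multiple of the bracket.
\end{theorem}

For degree reasons, $m_n$ contains $n-2$ brackets, and $m_{p,q}$ is a Lie polynomial. We multiply the bracket by $\hbar$, so that the series below converge. Our algebras have a unit, which is central for the bracket.

\begin{lemma}\label{lem:unit}
The operations $m_n$ $(n\geq3)$ and $m_{p,q}$ $(p,q\geq1)$ are normalized, i.e., they vanish when one argument is $1$. Moreover $m_3=0$.
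\end{lemma}

\begin{proof}
Lie polynomials in at least two letters are normalized. The multilinear operations on unital Gerstenhaber algebras form a cosimplicial space, with the Hochschild differential $b$. The $A_\infty$ relations express $b(m_n)$ through compositions of the $m_i$ with $3\leq i<n$. By induction $b(m_n)$ is normalized. The quotient by the normalized subcomplex is acyclic, so $m_n-b(f)$ is normalized for some $f$ with $n-1$ arguments and $n-2$ brackets. Such an $f$ is a Lie polynomial. Hence $b(f)$ and $m_n$ are normalized. Finally, no nonzero combination of $x\{y,z\}$, $y\{x,z\}$, $z\{x,y\}$ is normalized.
\end{proof}

Suppose that a Lie algebra $\mathfrak s$ \emph{operates} on $A$. By this we mean that we have anticommuting derivations $\iota_x$ $(x\in\mathfrak s)$ of the product and of the bracket, of degree $-1$, such that $L_x=[d,\iota_x]$ satisfies $[L_x,\iota_y]=\iota_{[x,y]}$.

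Let $V,W$ be $\mathfrak s$-modules. An element of $\Hom(V,A\otimes W)[[\hbar]]$ is \emph{basic} if it is invariant and killed by the $\iota_x$. A \emph{connection} on $V$ is an invariant $\alpha\in\Hom(V,A^1\otimes V)[[\hbar]]$ such that $\iota_x\alpha$ is the action of $x$ on $V$. Its curvature is $\sum_nm_n(\alpha,\dots,\alpha)$. By Lemma \ref{lem:unit}, $\iota_x$ maps the curvature to $L_x\alpha+[x,\alpha]=0$, so the curvature is basic.

If $\alpha$ is flat, then $e^\alpha=\sum\alpha^{\otimes n}$ is closed and group-like. We twist by these elements in the usual way. Inserting them before, between and after the arguments of the $m_n$ gives an $A_\infty$-category, whose objects are the modules with a flat connection. Define $\alpha\boxtimes\beta$ by $e^{\alpha\boxtimes\beta}=e^\alpha*e^\beta$. Since $*$ is an associative morphism of dg coalgebras, the same insertions make $\boxtimes$ a strictly associative $A_\infty$-bifunctor.

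By Lemma \ref{lem:unit}, $\alpha\boxtimes\beta$ is a connection on the tensor product of the modules, and all the twisted operations preserve basic elements. Taking $H^0$ of the basic complexes, we obtain a strict monoidal category $\cC(A,\mathfrak s)$. It is functorial in $A$ and under restriction of $\mathfrak s$. Call a morphism \emph{constant} if its coefficients are multiples of $1\in A$. Composition with a constant morphism is undeformed, and so is the tensor product of two constant morphisms.

\subsection{The category attached to the base}

Since $\h^*$ is abelian, $\h$ operates by contractions on the algebra $B=\wedge\h^*\otimes\cB$ of Section \ref{s:MC}.

\begin{proposition}\label{prop:HC}
After a universal rescaling of $\hbar$, the category $\cC(B,\h)$ has the following description. Its objects are the $\h$-modules. Its morphisms are the elements of $\Hom_\h(V,W\otimes\cB_\hbar)$, composed using the product of $\cB_\hbar$. One has $\id\boxtimes f=f^{2,3}$ and $f\boxtimes\id=f^{1,23}$. The identification is induced by an equivariant automorphism $T=\id+O(\hbar)$ of the space $\cB[[\hbar]]$, with $T(1)=1$.
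\end{proposition}

\begin{proof}
The elements of $B$ killed by all contractions are those of $\cB$. So the only connection on a module is $\xi$, and it is flat because $\{\xi^i,\xi^j\}=0$. The basic complexes are the spaces $\Hom_\h(V,W\otimes\cB)[[\hbar]]$, placed in degree $0$. In the twisted operations, each inserted $\xi$ must act as a derivative. So, at each order in $\hbar$, composition and $\boxtimes$ are polydifferential operators.

Let $\tau$ be the morphism from the module $\cB$ to the trivial module given by $\id_\cB$. Then $\tau\boxtimes\tau=\tau\circ\star$, where $\star$ is an invariant associative bidifferential deformation of the product of $\cB$, with polynomial coefficients.

Let $\lambda$ be the restriction of $\tau$ to the linear functions $\h\subset\cB$. A Lie polynomial in one linear function and at least two $\xi^i$ is zero. So only $m_{1,1}$ deforms $\lambda\boxtimes\id_V$ and $\id_V\boxtimes\lambda$, and it contributes to them with opposite signs. After rescaling $\hbar$, we obtain
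\begin{equation}\label{R}
(\lambda\boxtimes\id_V)(x\otimes v)=(\id_V\boxtimes\lambda)(v\otimes x)+\hbar\,xv.
\end{equation}
Taking $V=\h$ and composing with $\lambda$ gives $x\star y-y\star x=\hbar[x,y]$ for $x,y\in\h$. So $\id_\h$ extends to an equivariant algebra map $T=\sum\hbar^kT_k$ from the PBW product on polynomials to $\star$, with $T_0=\id$.

We claim that each $T_k$ is a differential operator. By induction, its Hochschild coboundary is bidifferential. Its commutators with the coordinate functions are therefore differential operators, which proves the claim. Thus $T$ extends to an algebra isomorphism $\cB_\hbar\to(\cB[[\hbar]],\star)$. For $\tau'=\tau\circ T$ we get
$$(\tau'\boxtimes\tau')(b\otimes b')=\tau'(bb'),\qquad
(\tau'\boxtimes\id_V)(b\otimes v)=(\id_V\boxtimes\tau')(b_{(-1)}v\otimes b_{(0)}),$$
where the product and the coaction are those of $\cB_\hbar$. Indeed, the second identity is (\ref{R}) for linear $b$. It follows for polynomial $b$ from the first identity, and for all $b$ because both sides are differential operators.

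View $f\in\Hom_\h(V,W\otimes\cB_\hbar)$ as a constant morphism $V\to W\otimes\cB$, and send it to $(\id_W\boxtimes\tau')\circ f$. This gives a bijection on morphisms, and the two identities show that it transports composition and tensor products as stated. It is in this sense that $T$ induces the identification.
\end{proof}

The bijection just constructed is the identity modulo $\hbar$ and on constant morphisms. It is natural with respect to maps of $\h$-modules.

\subsection{The universal dynamical $r$-matrix}

Let $A$ be the free unital Gerstenhaber algebra on $\bigoplus_{n\geq1}\wedge^n\g^*$, with $\wedge^n\g^*$ placed in degree $2-n$. Let $\Theta=\sum\Theta_n$ be the canonical element, where $\Theta_n\in A^{2-n}\otimes\wedge^n\g$. Define derivations $d$ and $\iota_x$ $(x\in\g)$ of both operations of $A$ by
\begin{equation}\label{univ}
d\Theta+\tfrac12[\Theta,\Theta]=1\otimes Z,\qquad\iota_x\Theta=1\otimes x.
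\end{equation}
Since $Z$ is central for the Schouten bracket, the Jacobi identity gives $d^2=0$. Also $L_x\Theta=-[x,\Theta]$, so $L_x$ is the coadjoint action. Thus $\g$ operates on $A$.

Let $\rho$ be as in Theorem \ref{thm:linear}. By (\ref{MC}), the assignment $\Theta\mapsto\xi+\rho$ defines a morphism of dg Gerstenhaber algebras $A\to B$. It commutes with $\iota_x$ for $x\in\h$. We obtain a strict monoidal functor
$$F_\rho:\cC(A,\g)\to\cC(B,\h).$$

\begin{lemma}\label{lem:acyc}
Let $V,W$ be $\g$-modules. The complex of basic elements of $\Hom(V,A\otimes W)$, with differential $d+[\Theta_1,-]$, has cohomology $\Hom_\g(V,W)$, placed in degree $0$.
\end{lemma}

\begin{proof}
Give $\wedge^n\g^*$ weight $n$. As a commutative algebra, $A=S(\g^*\oplus\ff')$, where $\ff'$ is the part of weight $\geq2$ of the free shifted Lie algebra on the generators. The common kernel of the $\iota_x$ is $S(\ff')$. Our complex is therefore $\Hom_\g(V,S(\ff')\otimes W)$, where $S(\ff')=A/\g^*A$ carries the quotient differential. It suffices to contract $S(\ff')$ equivariantly onto $\CC$.

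Grade $S(\ff')$ by the weight $w$ and the symmetric degree $k$. Its differential is $d_0+d_1+d_2$, where the three terms come from the bracket of $A$, the bracket of $\g$, and $Z$ in (\ref{univ}). Their bidegrees are $(0,0)$, $(1,1)$ and $(-3,-1)$.

The complex $(\g^*\oplus\ff',d_0)$ is the Quillen resolution of the abelian Lie algebra $\g^*$. So $(\ff',d_0)$ is acyclic, and $(S(\ff'),d_0)$ has a $GL(\g)$-equivariant contraction onto $\CC$, of bidegree $(0,0)$. The quantity $w-k$ is preserved by $d_1$ and lowered by $d_2$. Moreover $d_1$ raises $k$, and $k\leq w-k$. So the homological perturbation series for $d_1+d_2$ is finite on each element, and gives the required contraction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $U_+\subset U(\g)$ be the augmentation ideal, with the adjoint action. We first construct a flat connection
$$\alpha\in(A^1\otimes U_+)^\g[[\hbar]],\qquad\alpha=\Theta_1+O(\hbar^2).$$
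The connection $\Theta_1$ is flat modulo $\hbar^2$, by (\ref{univ}) and because $m_3=0$. By the Bianchi identity, the leading term of the curvature of an approximate solution is a basic $2$-cocycle. By Lemma \ref{lem:acyc}, a basic correction removes it. This gives $\alpha$. By the same lemma, $V\mapsto(V,\alpha_V)$ is a fully faithful functor from $\g$-modules, with scalars extended to $\CC[[\hbar]]$, to $\cC(A,\g)$.

Next we construct a closed basic morphism
$$j:\alpha^{12}\to\alpha^1\boxtimes\alpha^2,\qquad j\in1+\hbar(A^0\otimes U_+^{\otimes2})[[\hbar]].$$
The obstructions are basic $1$-cocycles, so they vanish by Lemma \ref{lem:acyc}. The first one is $m_{1,1}(\Theta_1^1;\Theta_1^2)$. The $\wedge^2\g$-component of (\ref{univ}) shows that we may take $j=1+c\hbar\Theta_2+O(\hbar^2)$, where $c\neq0$ is a universal constant.

The element $j$ defines a natural isomorphism. By full faithfulness, there is a unique natural automorphism $\Phi$ of the triple tensor product of $\g$-modules such that
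\begin{equation}\label{j}
(j\boxtimes\id)\circ j^{12,3}=(\id\boxtimes j)\circ j^{1,23}\circ\Phi
\end{equation}
in $\cC(A,\g)$. So $\Phi\in(U(\g)^{\otimes3})^\g[[\hbar]]$. It satisfies the pentagon equation because $\boxtimes$ is strictly associative. It is counital because $j$ is the identity when one of the modules is trivial. It was constructed without reference to $\h$ or $\rho$.

Let $\Psi$ correspond to $F_\rho(j)$ under Proposition \ref{prop:HC}. It is natural in both $\g$-modules, so it is an element of $(U(\g)^{\otimes2}\otimes\cB)^\h[[\hbar]]$. The image of (\ref{j}) is exactly (\ref{Q1}). We have $\Psi=1+c\hbar\rho+O(\hbar^2)$, and the coefficient of $\hbar$ in (\ref{j}) gives $\Phi=1+O(\hbar^2)$.

It remains to find $c$. The coefficient of $\hbar^2$ in (\ref{Q1}) shows that $E_{2c\rho}$ is constant. Take for $\g$ the Heisenberg algebra $[x,y]=z$, and $\h=\CC z$. For $\rho=f(\lambda)\,x\wedge y$, the only component of $E_\rho$ is $f^2+f'$. So $f=1/\lambda$ is a solution with $Z=0$, and $E_{2c\rho}$ is constant only if $2c=1$.
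\end{proof}

\end{document}
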